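\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{problem}[thm]{Problem}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}

\begin{document}

\title[The uniform structure of $\ell_1$ and $L_1$.]{The spaces $\ell_1$ and $L_1$ are not determined by their uniform structure.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a Banach space $Z$ which is uniformly homeomorphic to $\ell_1$, fails the Radon-Nikod\'ym property, and is not complemented in its bidual. It follows that none of $\ell_1$, $L_1$, the Hardy space $H_1$ and the trace class is determined by its uniform or coarse structure. The space $Z$ has no asymptotically uniformly convex renorming, so the existence of such a renorming is not a uniform invariant. We also obtain a new space in the uniform class of the Tsirelson space. The proof rests on operators on $L_1$ which are compact for convergence in measure.
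\end{abstract}

\maketitle

\section{Introduction.}

This paper concerns the classification of Banach spaces as metric spaces. A bijection between Banach spaces is a \emph{uniform homeomorphism} if it and its inverse are uniformly continuous. Such a map satisfies
$$L^{-1}\|x-y\|-L\leq \|f(x)-f(y)\|\leq L\|x-y\|+L$$
for some $L>0$, so it is also a coarse equivalence and a coarse Lipschitz embedding (see \cite{BeL}, Chapter 1). A Banach space $X$ is \emph{determined by its uniform} (resp. \emph{coarse}) \emph{structure} if all Banach spaces uniformly homeomorphic (resp. coarsely equivalent) to $X$ are linearly isomorphic to it.

M. Ribe found the first separable space which is not determined by its uniform structure \cite{Ri}. On the other hand, W. Johnson, J. Lindenstrauss and G. Schechtman proved that $\ell_p$ is so determined when $1<p<\infty$ \cite{JLS}. N. Kalton and N. Randrianarivony extended this to finite sums of these spaces with no Hilbertian summand \cite{KR}. The endpoint has been open since \cite{JLS} (see \cite{BeL}, \cite{GLZ} and \cite{BaL} for background).

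\begin{problem}\label{P1}
Are $\ell_1$ and $L_1$ determined by their uniform structure?
\end{problem}

There was some evidence for a positive answer. Johnson, B. Maurey and Schechtman showed that a space uniformly homeomorphic to $\ell_1$ is an $\mathcal{L}_1$-space \cite{JMS}. By a theorem of D. Lewis and C. Stegall \cite{LS}, it is therefore isomorphic to $\ell_1$ as soon as it is complemented in its bidual and has the Radon-Nikod\'ym property. Kalton constructed two non isomorphic $\mathcal{L}_1$-spaces which are uniformly homeomorphic \cite{K1}, but his examples do not settle Problem \ref{P1}.

A second question concerns asymptotic structure. G. Godefroy, Kalton and G. Lancien proved that, among separable spaces, the existence of an asymptotically uniformly smooth renorming is preserved by uniform homeomorphisms \cite{GKLa}. For convexity, Kalton obtained lower estimates on spreading models \cite{K2}, but as far as we know the following was open.

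\begin{problem}\label{P2}
Suppose that $X$ is uniformly homeomorphic to an asymptotically uniformly convex space, or just coarse Lipschitz embeds into one. Must $X$ have an asymptotically uniformly convex renorming?
\end{problem}

The norm of $\ell_1$ is asymptotically uniformly convex. Our main theorem answers both problems in the negative (see Section \ref{background} for definitions).

\begin{thm}\label{main}
There is a closed subspace $Z$ of $L_1$ which is uniformly homeomorphic to $\ell_1$ and has the following properties.
\begin{enumerate}[(i)]
\item $Z$ fails the point of continuity property. In particular, it fails the Radon-Nikod\'ym property, has no asymptotically uniformly convex renorming, and does not embed linearly into $\ell_1$.
\item $Z$ is not complemented in its bidual.
\end{enumerate}
\end{thm}

So both hypotheses of the Lewis-Stegall theorem can fail. Property (ii) allows us to pass from $\ell_1$ to other classical spaces.

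\begin{cor}\label{classical}
Let $X$ be a Banach space with a complemented copy of $\ell_1$. If $X$ is complemented in its bidual, or has the point of continuity property, then it is determined neither by its uniform structure nor by its coarse structure. This applies to $\ell_1$, $L_1$, the Hardy space $H_1$ and the trace class $S_1$.
\end{cor}

Let $T^p$ be the $p$-convexification of the Tsirelson space $T=T^1$, and let $X=T^{p_1}\oplus\ldots\oplus T^{p_n}$, with $p_1<\ldots<p_n$. Extending a result of \cite{JLS}, B. M. Braga proved that if $p_1>1$ and no $p_j$ equals $2$, then the spaces uniformly homeomorphic to $X$ are exactly the spaces $X\oplus\bigoplus_{j\in F}\ell_{p_j}$, with $F\subset\{1,\ldots,n\}$ \cite{Br}. He asked what can be said for $T$ itself. We show that this description breaks down at $p_1=1$.

\begin{cor}\label{tsirelson}
$T$ is uniformly homeomorphic to $T\oplus Z$, which is isomorphic neither to $T$ nor to $T\oplus\ell_1$.
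\end{cor}

Let us explain the construction and the plan of the paper. Fix the natural quotient map $Q:\ell_1\to L_1$ described in Section \ref{background}. To an operator $K$ on $L_1$ we associate the Banach space
\begin{equation}\label{ZK}
Z_K=\{(f,x)\in L_1\oplus_1\ell_1\mid Qx=f-Kf\}.
\end{equation}
For $K=0$ this is the graph of $Q$, which is isomorphic to $\ell_1$. We call $K$ \emph{compact in measure} if the image of the unit ball is totally bounded for convergence in measure. In Section \ref{lifting}, we show that these operators have uniformly continuous liftings through $Q$, and we deduce the following.

\begin{thm}\label{engine}
If $K:L_1\to L_1$ is compact in measure, then $Z_K$ is uniformly homeomorphic to $\ell_1$.
\end{thm}

To change the linear structure, we need $I-K$ to be far from invertible, even modulo the operators which factor through $\ell_1$. In Section \ref{measures}, we build a probability measure on the Cantor group whose convolution operator is compact in measure although all its powers are singular. In Section \ref{final}, we use it to prove Theorem \ref{main} and its corollaries.

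Several ingredients have a history. The use of nonlinear liftings to produce homeomorphisms goes back to I. Aharoni and Lindenstrauss \cite{AL}, and was developed in \cite{GK} and \cite{K1}. The kernel of $Q$ is the space studied by Lindenstrauss in \cite{L}. J. Bourgain and H. Rosenthal constructed a subspace of $L_1$ without the Radon-Nikod\'ym property whose unit ball is relatively compact in measure \cite{BR}. Our Lemma \ref{gadget} is in the spirit of their work, of J. Roberts's needle points \cite{Ro}, and of M. Talagrand's use of widely separated scales \cite{Ta}. The relation between compactness in measure and \emph{linear} embeddability into $\ell_1$ was studied by Godefroy, Kalton and D. Li \cite{GKLi}.

We do not settle the Lipschitz version of Problem \ref{P1}. The Lipschitz isomorphism problem for general separable spaces was recently answered in the negative \cite{O}, but to our knowledge it remains open for $\ell_1$.

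\section{Notation and background.}\label{background}

\subsection{Basic definitions.}
Banach spaces are real, operators are bounded and linear, and $B_X$ is the closed unit ball of $X$. Throughout, $(\Omega,\PP)$ is a probability space equipped with an increasing sequence $(\Sigma_m)_{m\geq0}$ of finite $\sigma$-algebras, whose atoms have positive measure and whose union generates the measurable sets. We write $L_1=L_1(\Omega,\PP)$, and we let $E_m$ be the conditional expectation onto $L_1(\Sigma_m)$. The $E_m$ are contractions which converge to the identity uniformly on totally bounded subsets of $L_1$.

\subsection{Convergence in measure.}
For a measurable function $g$, put
$$|g|_0=\int\min\{|g|,1\}\,d\PP.$$
This functional is subadditive and defines the topology of convergence in measure. It satisfies
\begin{equation}\label{zero}
|g|_0\leq\|g\|_1,\qquad |g|_0\leq\PP(g\neq0),\qquad |ag|_0\leq\max\{1,|a|\}\,|g|_0\quad(a\in\R).
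\end{equation}
An operator $K:X\to L_1$ is \emph{compact in measure} if $K(B_X)$ is totally bounded for $|\cdot|_0$. By \eqref{zero}, these operators form a norm closed linear space, and $KU$ is compact in measure whenever $K$ is and $U$ is an operator into $X$.

We will also use the following elementary fact:
\begin{equation}\label{peak}
\text{if }\|g_n\|_1=1\text{ and }\PP(g_n\neq0)\to0,\text{ then }\|g_n+h\|_1\to1+\|h\|_1,\text{ for all }h\in L_1.
\end{equation}

\subsection{The quotient map.}
The space $(\bigoplus_{m\geq0}L_1(\Sigma_m))_{\ell_1}$ is isometric to $\ell_1$, and we identify the two. Let $J_m:L_1(\Sigma_m)\to\ell_1$ be the inclusion of the $m$-th summand, and define
$$Q:\ell_1\to L_1,\qquad Q\big((x_m)_{m\geq 0}\big)=\sum_{m\geq0}x_m.$$
Then $\|Q\|=1$, and $QJ_m$ is the identity on $L_1(\Sigma_m)$. The map $Q$ is onto, since every $g\in L_1$ is the sum of an absolutely convergent series of functions from $\bigcup_mL_1(\Sigma_m)$.

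\subsection{Points of continuity and asymptotic uniform convexity.}
A Banach space has the \emph{point of continuity property} if each of its nonempty bounded subsets has nonempty relatively weakly open subsets of arbitrarily small diameter. This property passes to subspaces and is an isomorphic invariant. It follows from the Radon-Nikod\'ym property, because slices are relatively weakly open. Separable duals have the Radon-Nikod\'ym property, so bounded martingales with values in $\ell_1$ converge almost everywhere (see \cite{DU}).

A space $X$ is \emph{asymptotically uniformly convex} if, for every $t>0$, there is $\delta>0$ with the following property: each unit vector $x$ admits a closed subspace $E$ of finite codimension such that $\|x+th\|\geq1+\delta$ for all unit vectors $h\in E$. The next lemma is well known (see \cite{JLPS}).

\begin{lemma}\label{AUC}
Asymptotically uniformly convex spaces have the point of continuity property.
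\end{lemma}

\begin{proof}
Otherwise there are a nonempty bounded set $C$ and $c>0$ such that each $y\in C$ is the weak limit of a net $(y_\alpha)$ in $C$ with $\|y_\alpha-y\|\geq2c$. Let $M=\sup_{y\in C}\|y\|$, take $\delta$ for $t=c/M$, and pick $y\in C$ with $(1+\delta)\|y\|>M$. Let $E$ be the subspace given for $y/\|y\|$. By convexity of the norm, $\|y+h\|\geq(1+\delta)\|y\|$ for all $h\in E$ with $\|h\|\geq c$. Since $\operatorname{dist}(y_\alpha-y,E)\to0$, we get $\liminf_\alpha\|y_\alpha\|>M$, which is absurd.
\end{proof}

\subsection{The lifting principle.}
A complemented subspace of a space which is complemented in its bidual is again complemented in its bidual. We need the following result of Lindenstrauss (see \cite{L} and \cite{KP}).

\begin{prop}\label{LLP}
Let $q:X\to L_1$ be a surjective operator. If $\ker q$ is complemented in its bidual, then $q$ has a bounded linear right inverse.
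\end{prop}

\section{Uniformly continuous liftings.}\label{lifting}

In this section we prove Theorem \ref{engine}. The idea is to cut a function into horizontal layers. This operation preserves $L_1$-distances, and on each layer compactness in measure becomes compactness in norm.

\begin{lemma}\label{layers}
Let $A\subset L_1$ be totally bounded for $|\cdot|_0$, and let $\delta>0$. There are a $1$-Lipschitz map $\varphi:L_1\to\ell_1$ with $\varphi(0)=0$ and a uniformly continuous map $\psi:(A,\|\cdot\|_1)\to\ell_1$ such that
$$\|\psi(g)\|\leq\delta\quad\text{and}\quad Q(\varphi(g)+\psi(g))=g,\quad\text{for all }g\in A.$$
\end{lemma}

\begin{proof}
For $k\geq1$, define $\theta_k:\R\to[-1,1]$ by
$$\theta_k(s)=\operatorname{sign}(s)\big(\min\{|s|,k\}-\min\{|s|,k-1\}\big).$$
Each $\theta_k$ is nondecreasing, and $\sum_k\theta_k(s)=s$. Hence $\sum_k|\theta_k(s)-\theta_k(s')|=|s-s'|$. Writing $\theta_k(g)$ for $\theta_k\circ g$, we obtain
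\begin{equation}\label{isom}
\sum_{k\geq1}\|\theta_k(g)-\theta_k(g')\|_1=\|g-g'\|_1\quad\text{and}\quad\sum_{k\geq1}\theta_k(g)=g,
\end{equation}
for all $g,g'\in L_1$. Moreover, $\|\theta_k(g)-\theta_k(g')\|_1\leq2|g-g'|_0$, so $\theta_k(A)$ is totally bounded in the norm of $L_1$. For each $k$ we can therefore choose $m(k,0)<m(k,1)<\ldots$ with
$$\|h-E_{m(k,j)}h\|_1\leq\delta2^{-k-j-2},\quad\text{for all }h\in\theta_k(A)\text{ and }j\geq0.$$
Define
\begin{align*}
\varphi(g)&=\sum_{k\geq1}J_{m(k,0)}E_{m(k,0)}\theta_k(g), &&g\in L_1,\\
\psi(g)&=\sum_{k\geq1}\sum_{j\geq1}J_{m(k,j)}\big(E_{m(k,j)}-E_{m(k,j-1)}\big)\theta_k(g), &&g\in A.
\end{align*}
By \eqref{isom}, the first series converges absolutely and $\varphi$ is $1$-Lipschitz. The term of index $(k,j)$ in the second series is a Lipschitz function of $g$, and its norm is at most $\delta2^{-k-j}$ on $A$. So this series converges uniformly on $A$, and $\psi$ is uniformly continuous and bounded by $\delta$. After applying $Q$, the sums over $j$ telescope, and we get $Q(\varphi(g)+\psi(g))=\sum_k\theta_k(g)=g$.
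\end{proof}

\begin{prop}\label{lift}
Let $X$ be a Banach space and let $K:X\to L_1$ be compact in measure. There is a uniformly continuous map $F:X\to\ell_1$ such that $Q\circ F=K$.
\end{prop}

\begin{proof}
For $n\geq0$, let $\varphi_n$ and $\psi_n$ be given by Lemma \ref{layers} for $A=K(2^{n+1}B_X)$ and $\delta=2^{-n}$. Let $(\lambda_n)_{n\geq0}$ be the piecewise affine partition of unity on $[0,\infty)$ with nodes $1,2,4,\ldots$, so that $\lambda_n(2^n)=1$ and $\lambda_0=1$ on $[0,1]$. The function $\lambda_n$ vanishes on $[2^{n+1},\infty)$ and is $2^{1-n}$-Lipschitz. At each point at most two of the $\lambda_n$ are nonzero. Put
$$u_n(x)=\lambda_n(\|x\|)\varphi_n(Kx),\qquad v_n(x)=\lambda_n(\|x\|)\psi_n(Kx),$$
where $v_n(x)=0$ if $\|x\|>2^{n+1}$. Then $F=\sum_nu_n+\sum_nv_n$ satisfies $Q\circ F=K$.

If $\|x\|\leq2^{n+1}$ and $x'\in X$, then
\begin{align*}
\|u_n(x)-u_n(x')\|&\leq\big|\lambda_n(\|x\|)-\lambda_n(\|x'\|)\big|\,\|\varphi_n(Kx)\|+\|\varphi_n(Kx)-\varphi_n(Kx')\|\\
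&\leq5\|K\|\,\|x-x'\|.
\end{align*}
As $u_n$ vanishes outside $2^{n+1}B_X$, it is $5\|K\|$-Lipschitz on $X$. For given $x$ and $x'$, at most four indices $n$ contribute, so $\sum_nu_n$ is $20\|K\|$-Lipschitz.

On $2^{n+1}B_X$, the map $v_n$ is a product of bounded uniformly continuous maps. If $\|x\|\leq2^{n+1}<\|x'\|$, then $\|v_n(x)-v_n(x')\|\leq\lambda_n(\|x\|)\leq2\|x-x'\|$. So $v_n$ is uniformly continuous on $X$. Since $\|v_n(x)\|\leq2^{-n}$ for all $x$, the sum $\sum_nv_n$ is uniformly continuous as well.
\end{proof}

\begin{proof}[Proof of Theorem \ref{engine}]
Let $F:L_1\to\ell_1$ be given by Proposition \ref{lift}, and define
$$\Phi(f,x)=x+F(f),\qquad\Psi(y)=\big(Qy,\;y-F(Qy)\big),$$
for $(f,x)\in Z_K$ and $y\in\ell_1$. Both maps are uniformly continuous. As $Q(y-F(Qy))=Qy-KQy$, the map $\Psi$ takes values in $Z_K$, and clearly $\Phi(\Psi(y))=y$. If $(f,x)\in Z_K$, then $Q\Phi(f,x)=(f-Kf)+Kf=f$, and so $\Psi(\Phi(f,x))=(f,x)$. Hence $\Phi:Z_K\to\ell_1$ is a uniform homeomorphism.
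\end{proof}

\begin{remark}
Let $E$ be a closed subspace of $L_1$ whose unit ball is relatively compact in measure, such as the space of \cite{BR}. Proposition \ref{lift}, applied to the inclusion of $E$, gives a uniformly continuous map $F:E\to\ell_1$ with $\|F(f)-F(g)\|\geq\|f-g\|_1$. So every such $E$ embeds into $\ell_1$ by a map which is both a uniform and a coarse Lipschitz embedding.
\end{remark}

\section{Convolution operators which are compact in measure.}\label{measures}

All groups below carry their normalized Haar measure. We start with a probability measure on a finite group which has very small support, and yet sends every function in the unit ball of $L_1$ close, in measure, to a constant. It is an average of random measures with small Fourier coefficients, chosen as in \cite{AR}.

\begin{lemma}\label{gadget}
Let $\eps\in(0,1)$ and $N\in\N$. There are a group $H=\Z_2^m$, a probability measure $\mu$ on $H$, and a set $D\subset H$ with the following properties.
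\begin{enumerate}[(i)]
\item For each $f\in B_{L_1(H)}$, there is $c\in\R$ with $|c|\leq\|f\|_1$ and $|\mu*f-c|_0\leq\eps$.
\item $|D|\leq|H|/2$, and $D$ contains the support of $\mu^{*r}$ for $0\leq r<N$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix an integer $L\geq2/\eps$, and then an integer $m$ so large that
$$\frac{2L+1}{m}\leq\frac\eps2\quad\text{and}\quad Nm^{4LN}\leq2^{m-1}.$$
Let $h_s=m^{4s}$ for $0\leq s\leq L$. For $1\leq s\leq L$, let
$$\eta_s=m^{-1}h_{s-1}^{-1/2}\quad\text{and}\quad d_s=2m/\eta_s^2=2m^3h_{s-1}.$$
Choose $d_s$ points of $H$ independently and uniformly. By Hoeffding's inequality, the average of a given nontrivial character over these points exceeds $\eta_s$ in absolute value with probability at most $2e^{-d_s\eta_s^2/2}=2e^{-m}$. Since $2^{m+1}e^{-m}<1$, there is a probability measure $\nu_s$, supported on at most $d_s$ points, whose nontrivial Fourier coefficients are all bounded by $\eta_s$. By Parseval's identity,
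\begin{equation}\label{gap}
\Big\|\nu_s*g-\int g\Big\|_2\leq\eta_s\|g\|_2,\quad\text{for all }g:H\to\R.
\end{equation}
We set $\mu=\frac1L\sum_{s=1}^L\nu_s$.

The support of $\mu$ has at most $2Lm^{4L-1}\leq m^{4L}$ points. So the union $D$ of the supports of $\mu^{*r}$, $0\leq r<N$, has at most $Nm^{4LN}\leq|H|/2$ points. This gives (ii).

For (i), let $\|f\|_1\leq1$. For each $s$, write $f=a_s+b_s+e_s$, where
$$a_s=f\,\mathbf 1_{\{|f|\leq h_{s-1}\}},\qquad b_s=f\,\mathbf 1_{\{h_{s-1}<|f|\leq h_s\}},\qquad e_s=f\,\mathbf 1_{\{|f|>h_s\}}.$$
Let $c=\frac1L\sum_s\int a_s$, so that $|c|\leq\|f\|_1$. We have
$$\mu*f-c=\frac1L\sum_{s=1}^L\Big(\nu_s*a_s-\int a_s\Big)+\frac1L\sum_{s=1}^L\nu_s*b_s+\frac1L\sum_{s=1}^L\nu_s*e_s.$$
As $\|a_s\|_2^2\leq h_{s-1}$, inequality \eqref{gap} shows that the first term has $L_1$-norm at most $1/m$. The functions $b_s$ are disjoint, so the second term has $L_1$-norm at most $1/L$. Finally, $e_s$ is supported on a set of measure at most $1/h_s$, so $\nu_s*e_s$ is supported on a set of measure at most $d_s/h_s=2/m$. By \eqref{zero},
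$$|\mu*f-c|_0\leq\frac1m+\frac1L+\frac{2L}m\leq\eps.\qedhere$$
\end{proof}

We now choose groups $G_j$, measures $\mu_j$ and sets $D_j\subset G_j$, for $j\geq1$, by induction. Write $M_0=1$ and $M_j=|G_1|\cdots|G_j|$. The triple $(G_j,\mu_j,D_j)$ is given by Lemma \ref{gadget} with
$$\eps=\eps_j=2^{-j}M_{j-1}^{-2}\quad\text{and}\quad N=4^j.$$
Let $G=\prod_{j\geq1}G_j$, and let $\Sigma_n$ be the $\sigma$-algebra generated by the first $n$ coordinates. We regard each $G_j$ as a subgroup of $G$, and each $\mu_j$ as a measure on $G$. For $n\geq0$, let
$$\kappa_n=\mu_{n+1}*\mu_{n+2}*\cdots$$
be the product measure whose $j$-th factor is $\delta_0$ for $j\leq n$ and $\mu_j$ for $j>n$.

\begin{prop}\label{compact}
For every $n\geq0$, convolution with $\kappa_n$ is compact in measure on $L_1(G)$.
\end{prop}

\begin{proof}
We first treat one coordinate at a time.

\medskip
\textbf{Claim:} If $g\in L_1(\Sigma_j)$ and $\|g\|_1\leq1$, there is $g'\in L_1(\Sigma_{j-1})$ with $\|g'\|_1\leq1$ and $|\mu_j*g-g'|_0\leq M_{j-1}\eps_j$.
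\medskip

Indeed, fix $a\in G_1\times\ldots\times G_{j-1}$. The function $g(a,\cdot)$ has norm at most $M_{j-1}$ in $L_1(G_j)$. Apply Lemma \ref{gadget}(i) to $g(a,\cdot)/M_{j-1}$ and use \eqref{zero}. We get a number $g'(a)$ with
$$|g'(a)|\leq\|g(a,\cdot)\|_{L_1(G_j)}\quad\text{and}\quad|\mu_j*g(a,\cdot)-g'(a)|_0\leq M_{j-1}\eps_j.$$
Averaging over $a$ proves the claim.

Now let $l>n$, and let $f\in L_1(\Sigma_l)$ with $\|f\|_1\leq1$. Put $g_l=f$, and use the claim to obtain $g_{j-1}$ from $g_j$, for $j=l,\ldots,n+1$. Since $\kappa_l*f=f$, we have
$$\kappa_n*f-g_n=\sum_{j=n+1}^l\mu_{n+1}*\cdots*\mu_{j-1}*(\mu_j*g_j-g_{j-1}),$$
where an empty convolution means $\delta_0$. The probability measure $\mu_{n+1}*\cdots*\mu_{j-1}$ is supported on at most $M_{j-1}$ points. As $|\cdot|_0$ is subadditive and translation invariant, convolution with this measure increases $|\cdot|_0$ by a factor of at most $M_{j-1}$. Hence
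$$|\kappa_n*f-g_n|_0\leq\sum_{j>n}M_{j-1}^2\eps_j=2^{-n}.$$
By density, every element of $\kappa_n*B_{L_1(G)}$ is at $|\cdot|_0$-distance at most $2^{-n}$ from the compact set $B_{L_1(\Sigma_n)}$.

This holds for every $n$. For $k>n$ we have $\kappa_n=\kappa_k*\mu_{n+1}*\cdots*\mu_k$, so $\kappa_n*B_{L_1(G)}\subset\kappa_k*B_{L_1(G)}$. Thus $\kappa_n*B_{L_1(G)}$ lies within $2^{-k}$ of a compact set for every $k>n$, and it is totally bounded.
\end{proof}

We also need measures which are almost invariant under the $\kappa_n$. Define
$$\sigma_j=4^{-j}\sum_{r=0}^{4^j-1}\mu_j^{*r}\quad\text{and}\quad\tau_n=\sigma_{n+1}*\sigma_{n+2}*\cdots,$$
the latter being again a product measure. Each $\sigma_j$ is a probability measure supported in $D_j$. For $0\leq i<j$, let
$$\beta_{ij}=\sigma_{i+1}*\cdots*\sigma_{j-1}*(\sigma_j-\mu_j*\sigma_j).$$
Since $\sigma_j-\mu_j*\sigma_j=4^{-j}(\delta_0-\mu_j^{*4^j})$, we have $\|\beta_{ij}\|\leq2\cdot4^{-j}$.

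\begin{lemma}\label{identity}
For every $i\geq0$, we have $\tau_i=\kappa_i*\tau_i+\sum_{j>i}\beta_{ij}*\kappa_j*\tau_j$.
\end{lemma}

\begin{proof}
For $j\geq i$, let $\alpha_j=\sigma_{i+1}*\cdots*\sigma_j*\kappa_j*\tau_j$. Then $\alpha_i=\kappa_i*\tau_i$. As $\kappa_{j-1}*\tau_{j-1}=\mu_j*\sigma_j*\kappa_j*\tau_j$, we have $\alpha_j-\alpha_{j-1}=\beta_{ij}*\kappa_j*\tau_j$ for $j>i$. So $(\alpha_j)_j$ converges in norm to the right hand side of the identity. The measures $\alpha_j$ and $\tau_i$ agree on $\Sigma_j$, so the limit is $\tau_i$.
\end{proof}

Finally, we record that these measures are singular. For $t\in G$, let $\chi_{n,t}$ be the indicator function of the atom of $\Sigma_n$ containing $t$, normalized in $L_1(G)$.

\begin{lemma}\label{singular}
Let $t\in G$ and $n,r\geq0$. The function $\tau_0*\chi_{n,t}$ is supported on a set of measure at most $2^{-n}$, and $\kappa_0^{*r}*\chi_{n,t}$ is supported on a set of measure at most $2^{r-n}$.
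\end{lemma}

\begin{proof}
The first function vanishes at $s\in G$ unless $s_j-t_j\in D_j$ for all $j\leq n$. The $j$-th factor of $\kappa_0^{*r}$ is $\mu_j^{*r}$, which is supported in $D_j$ when $j>r$. So the second function vanishes at $s$ unless $s_j-t_j\in D_j$ for all $r<j\leq n$. Now use $|D_j|\leq|G_j|/2$.
\end{proof}

\section{Spaces uniformly homeomorphic to $\ell_1$.}\label{final}

We apply Theorem \ref{engine} to two operators, one for each item of Theorem \ref{main}. The first is
$$K_0:L_1(G)\to L_1(G),\qquad K_0f=\kappa_0*f.$$
It is compact in measure by Proposition \ref{compact}.

\begin{prop}\label{bidual}
The space $Z_{K_0}$ is not complemented in its bidual.
\end{prop}

\begin{proof}
Suppose it is. The operator $q:L_1(G)\oplus_1\ell_1\to L_1(G)$ given by $q(f,x)=f-K_0f-Qx$ is surjective, and its kernel is $Z_{K_0}$. By Proposition \ref{LLP}, there are operators $U:L_1(G)\to L_1(G)$ and $R:L_1(G)\to\ell_1$ with
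$$(I-K_0)U=I+QR.$$
Fix $N\in\N$, and multiply on the left by $A=\frac1N\sum_{r=0}^{N-1}K_0^r$. Since $A(I-K_0)=\frac1N(I-K_0^N)$ and $\|K_0\|=1$, we obtain
\begin{equation}\label{cesaro}
\|A+AQR\|\leq\frac{2\|U\|}N.
\end{equation}

The functions $t\mapsto R\chi_{n,t}$ form a bounded martingale with values in $\ell_1$. Pick a point $t$ at which it converges. Then $AQR\chi_{n,t}$ converges in $L_1(G)$ as $n\to\infty$. On the other hand, $A\chi_{n,t}$ is nonnegative with integral $1$, and by Lemma \ref{singular} the measure of its support tends to $0$. By \eqref{peak},
$$\liminf_n\|A\chi_{n,t}+AQR\chi_{n,t}\|_1\geq1.$$
This contradicts \eqref{cesaro} when $N>2\|U\|$.
\end{proof}

The second operator will have many fixed points. Let $\Omega=G\times\{0,1,2,\ldots\}$, where $G\times\{i\}$ carries $2^{-i-1}$ times Haar measure. As the $m$-th finite $\sigma$-algebra on $\Omega$, we take the one generated by the sets $B\times\{i\}$, with $i<m$ and $B\in\Sigma_m$. We identify
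$$L_1(\Omega)=\Big(\bigoplus_{i\geq0}L_1(G)\Big)_{\ell_1}$$
isometrically, by letting $f=(f_i)_{i\geq0}$ correspond to the function $(t,i)\mapsto2^{i+1}f_i(t)$. By \eqref{zero},
\begin{equation}\label{coordinates}
|f|_0\leq\sum_{i=0}^n|f_i|_0+2^{-n-1},\quad\text{for all }n\geq0.
\end{equation}
Define $K_1:L_1(\Omega)\to L_1(\Omega)$ and $S:L_1(G)\to L_1(\Omega)$ by
$$(K_1f)_i=\kappa_i*f_i+\sum_{j>i}2^{j-i}\kappa_j*\beta_{ij}*f_j\quad\text{and}\quad(Sg)_i=2^{-i}\tau_i*g.$$

\begin{lemma}\label{fixed}
The operator $K_1$ is bounded and compact in measure, and $K_1S=S$.
\end{lemma}

\begin{proof}
For $i<j$, we have $2^{j-i}\|\beta_{ij}\|\leq2^{1-i-j}$. Summing over $i$ gives $\|K_1\|\leq3$. For fixed $i$, the same estimate shows that the operator $f\mapsto(K_1f)_i$ is the sum of a norm convergent series of operators. Each of them is compact in measure by Proposition \ref{compact}, and hence so is their sum. By \eqref{coordinates}, $K_1$ is compact in measure. Finally, Lemma \ref{identity} gives
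$$(K_1Sg)_i=2^{-i}\Big(\kappa_i*\tau_i+\sum_{j>i}\beta_{ij}*\kappa_j*\tau_j\Big)*g=2^{-i}\tau_i*g=(Sg)_i.\qedhere$$
\end{proof}

\begin{prop}\label{PCP}
The space $Z_{K_1}$ fails the point of continuity property.
\end{prop}

\begin{proof}
Let $\mathcal{D}=\{g\in L_1(G)\mid g\geq0,\ \int g=1\}$. By Lemma \ref{fixed} and \eqref{ZK}, the formula $Vg=(Sg,0)$ defines an operator $V:L_1(G)\to Z_{K_1}$. We show that every nonempty relatively weakly open subset $W$ of the bounded set $V(\mathcal{D})$ has diameter at least $2$.

Pick $g\in\mathcal{D}$ with $Vg\in W$. Since $V$ is weakly continuous, there are a bounded measurable function $u:G\to\R^k$ and $\eps>0$ such that
$$g'\in\mathcal{D}\ \text{ and }\ \Big\|\int g'u-\int gu\Big\|<\eps\quad\Longrightarrow\quad Vg'\in W.$$
By the martingale convergence theorem, $\int\chi_{n,t}u\to u(t)$ for all $t$ in a set $G'$ of full measure. The vector $\int gu$ belongs to the closed convex hull of $u(G')$. So there are $t_1,\ldots,t_l\in G'$ and convex coefficients $a_1,\ldots,a_l$ with $\|\sum_ia_iu(t_i)-\int gu\|<\eps$. Put
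$$g_n=\sum_{i=1}^la_i\chi_{n,t_i}\in\mathcal{D}.$$
Then $Vg_n\in W$ for all large $n$. The functions $\tau_0*g$ and $\tau_0*g_n$ have norm $1$. By Lemma \ref{singular}, the latter is supported on a set of measure at most $l2^{-n}$. Hence, by \eqref{peak},
$$\|Vg_n-Vg\|\geq\|\tau_0*g_n-\tau_0*g\|_1\longrightarrow2.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $Z=Z_{K_0}\oplus_1Z_{K_1}$. This is a closed subspace of $L_1(G)\oplus_1\ell_1\oplus_1L_1(\Omega)\oplus_1\ell_1$, so it embeds isometrically into $L_1[0,1]$. By Theorem \ref{engine}, both summands of $Z$ are uniformly homeomorphic to $\ell_1$. Hence $Z$ is uniformly homeomorphic to $\ell_1\oplus_1\ell_1=\ell_1$. Item (i) follows from Proposition \ref{PCP} and Lemma \ref{AUC}, and item (ii) follows from Proposition \ref{bidual}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{classical}]
As $X$ contains a complemented copy of $\ell_1$, it is isomorphic to $X\oplus\ell_1$. So it is uniformly homeomorphic, and hence coarsely equivalent, to $X\oplus Z$. By Theorem \ref{main}, the space $X\oplus Z$ is not complemented in its bidual and fails the point of continuity property. Therefore it is not isomorphic to $X$. The four spaces listed contain complemented copies of $\ell_1$. Among them, $\ell_1$, $H_1$ and $S_1$ are duals, and $L_1$ is complemented in its bidual.
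\end{proof}

\begin{proof}[Proof of Corollary \ref{tsirelson}]
By \cite{JLS}, 5.7, the space $T$ is uniformly homeomorphic to $T\oplus\ell_1$, and thus to $T\oplus Z$. Both $T$ and $T\oplus\ell_1$ are separable duals, while $T\oplus Z$ fails the Radon-Nikod\'ym property.
\end{proof}

\begin{remark}
The space $Z$ has the Schur property. Indeed, let $K$ be compact in measure and let $(f_n,x_n)_n$ be weakly null in $Z_K$. Then $\|x_n\|\to0$, so $\|f_n-Kf_n\|_1\to0$. The sequence $(Kf_n)_n$ is weakly null, hence uniformly integrable, and it is totally bounded in measure. So it tends to $0$ in norm, and so does $(f_n)_n$.
\end{remark}

Since the Radon-Nikod\'ym property is a Lipschitz invariant, $Z$ is not Lipschitz isomorphic to $\ell_1$. We close with two questions which our method leaves open.

\begin{problem}
Are $\ell_1$ and $L_1$ determined by their Lipschitz structure?
\end{problem}

\begin{problem}
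Is there a linear description of the Banach spaces uniformly homeomorphic to $\ell_1$? How many isomorphism types do they form?
\end{problem}

\end{document}
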